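\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Griff}{{\rm Griff}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}

\title{Unirational varieties in positive characteristic and two questions on $1$-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract} We work over an algebraically closed field of characteristic $p>0$ which is not algebraic over $\F_p$. We construct a smooth projective unirational threefold violating the integral Tate conjecture for $1$-cycles at a prime $\ell\neq p$. For odd $p$, we construct a smooth projective unirational fourfold whose Griffiths group of $1$-cycles has infinite $\ell$-torsion. The recent theorems on $1$-cycles of separably rationally connected varieties thus do not extend to rationally connected varieties.
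\end{abstract}

\section{Introduction}
Let $k$ be an algebraically closed field and $X$ a smooth projective $k$-variety of dimension $d$. For each prime $\ell$ invertible in $k$, there is a cycle class map
\begin{equation}\label{eqcl} \CH_1(X)\otimes\Z_\ell\rightarrow H^{2d-2}(X,\Z_\ell(d-1))\end{equation}
with values in \'etale cohomology. The Griffiths group $\Griff_1(X)$ is the group of $1$-cycles annihilated by all these maps, modulo algebraic equivalence. Suppose that $X$ is rationally connected, for instance unirational. Then the cokernel of (\ref{eqcl}) is finite and $\Griff_1(X)$ has finite exponent (see Lemma \ref{leBS}). The integral Tate conjecture for $1$-cycles on $X$ therefore amounts to the first part of the following

\begin{question}\label{question} Let $X$ be smooth, projective and rationally connected.

(a) Is the map (\ref{eqcl}) surjective?

(b) Is the $\ell$-primary part of $\Griff_1(X)$ trivial?
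\end{question}

Over $\mathbb{C}$, these questions are due to Soul\'e and Voisin \cite{SV} and to Voisin \cite{Vsurvey} respectively. For complex threefolds, (a) was proved in \cite{Vuniruled} and (b) in \cite{BS}. Hu and Wu \cite{HW} recently proved (a) over $\mathbb{C}$ in all dimensions. Tian and Xu \cite{TX} answer both (a) and (b) affirmatively, in any characteristic, for \emph{separably} rationally connected varieties.

In characteristic $p>0$, separable rational connectedness is a real restriction. It fails for Shioda's unirational surfaces of general type \cite{Sh74}, and even for some smooth Fano varieties \cite{WW}. To our knowledge, Question \ref{question} has remained open without it. We show that both parts then have a negative answer.

In the two theorems below, $k$ is any algebraically closed field of characteristic $p>0$ which is not algebraic over $\F_p$, and $\ell$ is any prime such that
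\begin{equation}\label{eqell} \ell\geq5\quad{\rm and}\quad \ell\ \text{divides}\ q+1\ \text{for some power}\ q\ \text{of}\ p.\end{equation}
For each $p$ there are infinitely many such primes. Indeed, the integers $p^{2^m}+1$, $m\geq1$, are divisible neither by $3$ nor by $4$, and no two of them share an odd prime factor.

\begin{theo}\label{theo1} There exist a smooth projective, simply connected, unirational threefold $X$ over $k$ and a morphism $f:X\rightarrow\PP^1$ with the following properties.

(i) The degree over $\PP^1$ of any curve in $X$ is divisible by $\ell$.

(ii) Some class $\alpha\in H^4(X,\Z_\ell(2))$ satisfies $f_*\alpha=1$ in $H^0(\PP^1,\Z_\ell)$.

\noindent In particular, the integral Tate conjecture for $1$-cycles fails on $X$, even modulo torsion.
\end{theo}

\begin{theo}\label{theo2} If $p$ is odd, there exists a smooth projective unirational fourfold $X$ over $k$ such that the groups $\CH_1(X)/\ell$ and $\Griff_1(X)[\ell]$ are infinite.
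\end{theo}

Products with projective spaces give examples in all higher dimensions. The dimensions cannot be lowered: (a) holds for surfaces by the Kummer sequence, and the argument of \cite{BS} gives (b) for threefolds. As for the assumption on $k$, Schoen \cite{Sch98} proved that the Tate conjecture for surfaces over finite fields implies the integral Tate conjecture for $1$-cycles over $\overline{\F}_p$. Theorem \ref{theo1} is thus expected to be false over the only algebraically closed field of characteristic $p$ that it excludes. We do not treat the primes which fail (\ref{eqell}), nor part (b) in characteristic $2$.

In Section \ref{secuni} we make Shioda's parametrization of Fermat surfaces equivariant under an involution. Theorem \ref{theo1} is proved in Section \ref{secthree}. The obstruction used there is the degeneration argument of Benoist and Ottem \cite{BO} (see also \cite{CT}). We convert it into a statement on degrees of multisections by means of a diagonal quotient, as Voisin does in \cite{Vrep} for complex threefolds fibered over an elliptic curve. Related complex examples fibered over $\PP^1$, which are not rationally connected, were found by Ottem and Suzuki \cite{OS}.

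Theorem \ref{theo2} is proved in Section \ref{secfour}. Complex varieties with infinite Chow groups modulo $\ell$ were constructed by Schoen \cite{Sch02} and Totaro \cite{Tot}, and Schreieder \cite{Schr} deduced the existence of complex fivefolds with infinite torsion in a Griffiths group. These results rest on a theorem of Bloch and Esnault \cite{BE}, which uses reduction from characteristic $0$ to characteristic $\ell$. Its role is played here by an elementary vanishing statement on singular surfaces, Proposition \ref{propvan}.

\medskip
\noindent{\bf Conventions.} From now on $k$, $\ell$ and $q$ are as above, and $\F\subset k$ is the algebraic closure of $\F_p$. We put $\Lambda=\Z/\ell$, and we fix a primitive $\ell$-th root of unity $\zeta\in\F$, which identifies $\mu_\ell$ with $\Lambda$. A cohomology class and its pull-backs are often denoted by the same letter.

\section{A discussion of unirational varieties\label{secuni}}
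We first recall what the method of Bloch and Srinivas \cite{BS} gives for $1$-cycles.

\begin{lemm}\label{leBS} Let $X$ be smooth, projective and rationally connected. Then the cokernel of (\ref{eqcl}) is finite, and the group of numerically trivial $1$-cycles modulo algebraic equivalence has finite exponent. If moreover $\CH_1(X)/\ell$ is infinite, then $\Griff_1(X)[\ell]$ is infinite.
\end{lemm}
\begin{proof} The group $\CH_0$ of $X$ is $\Z$ over any algebraically closed extension of $k$. By \cite{BS} and de Jong's alterations \cite{dJ}, there are an integer $N>0$, a smooth projective scheme $D$ of pure dimension $d-1$, a morphism $j:D\rightarrow X$ and a cycle $\Gamma\in\CH_d(D\times X)$ with
$$N\Delta_X=N(X\times x)+(j,{\rm Id})_*\Gamma\ \ {\rm in}\ \CH_d(X\times X),$$
where $x$ is a point of $X$. Hence $Nz=\Gamma_*(j^*z)$ for $z$ in $\CH_1(X)$ or in $H^{2d-2}(X,\Z_\ell(d-1))$. As the top cohomology of $D$ is generated by classes of points, $N$ annihilates the cokernel of (\ref{eqcl}). If $z$ is a numerically trivial $1$-cycle, then $j^*z$ has degree $0$ on each component of $D$, so $Nz$ is algebraically trivial.

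Let $\mathcal{N}$ be the group of numerically trivial $1$-cycles modulo algebraic equivalence. Algebraically trivial cycles form a divisible subgroup of $\CH_1(X)$, and $1$-cycles modulo numerical equivalence form a finitely generated group. So if $\CH_1(X)/\ell$ is infinite, $\mathcal{N}/\ell$ is infinite. As $\mathcal{N}$ has finite exponent, $\mathcal{N}[\ell]$ is then infinite. Finally $\Griff_1(X)[\ell]$ is the kernel of the map from $\mathcal{N}[\ell]$ to the torsion subgroup of $H^{2d-2}(X,\Z_\ell(d-1))$, which is finite.
\end{proof}

\subsection{Fermat surfaces with a dihedral action}
Consider over $\F$ the smooth surface
$$Y=\{x_0^\ell-x_1^\ell+x_2^\ell-x_3^\ell=0\}\subset\PP^3$$
and its automorphisms
$$g(x)=(\zeta x_0:\zeta^{-1}x_1:\zeta^2x_2:\zeta^{-2}x_3),\qquad \iota(x)=(x_1:x_0:x_3:x_2).$$
They satisfy $\iota g\iota=g^{-1}$ and generate a dihedral group $G$ of order $2\ell$. The involution $\iota$ fixes the point $(1:1:0:0)\in Y$. Since $\ell\geq5$, the only fixed points of $g$ in $\PP^3$ are the coordinate points, so $\langle g\rangle$ acts freely on $Y$. We put $Z:=Y/\langle g\rangle$ and we denote by $\sigma\in H^1(Z,\Lambda)$ the class of the cover $Y\rightarrow Z$. The involution $\iota$ descends to $Z$, and
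\begin{equation}\label{eqanti}\iota^*\sigma=-\sigma.\end{equation}
Shioda \cite{Sh74} proved that $Y$ is unirational. We need the following refinement.

\begin{prop}\label{propuni} Let $T$ be a projective $k$-variety with an involution $\iota\neq{\rm Id}$ such that $T/\iota$ is rational. Then the diagonal quotient $(Y\times T)/\iota$ is unirational.
\end{prop}
\begin{proof} Raising the coordinates to the power $(q+1)/\ell$ gives a dominant $\iota$-equivariant morphism to $Y$ from the surface
$$H=\{x_0^{q+1}-x_1^{q+1}+x_2^{q+1}-x_3^{q+1}=0\}.$$
The field $k(H)$ is generated by
$$u_0=\frac{x_0}{x_0-x_1},\qquad u_1=\frac{x_2}{x_0-x_1},\qquad r=\frac{x_2-x_3}{x_0-x_1}.$$
The involution acts by $(u_0,u_1,r)\mapsto(1-u_0,r-u_1,r)$, and the equation of $H$ reads
$$u_0^q+ru_1^q+u_0+r^qu_1=1+r^{q+1}.$$
We adjoin $\rho=r^{1/q}$ and extend $\iota$ to this purely inseparable extension, so that $\iota(\rho)=\rho$. Setting $w:=u_0+\rho u_1$, the equation becomes
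$$u_0+\rho^{q^2}u_1=1+r^{q+1}-w^q.$$
Together with the definition of $w$, this is an invertible linear system in $u_0,u_1$. Thus $k(H)(\rho)=k(\rho,w)$. Furthermore $\iota(w)=b-w$, where $b=1+\rho^{q+1}$.

Choose $\theta,\delta\in k(T)$ with $\theta+\iota(\theta)=1$ and $\iota(\delta)=-\delta\neq0$. The function $w':=\delta(w-b\theta)$ is invariant under the diagonal involution. It follows that
$$k(Y\times T)^\iota\subset k(T)(\rho,w')^\iota=k(T)^\iota(\rho,w'),$$
and the last field is purely transcendental over $k$.
\end{proof}

The next lemma will be used only in Section \ref{secfour}.

\begin{lemm}\label{lecorr} Let $E_0$ be a supersingular elliptic curve over $\F$ and let $\sigma_0\in H^1(E_0,\Lambda)$. There exists $\Gamma\in\CH_1(E_0\times Z)$ such that $\Gamma^*\sigma=\sigma_0$.
\end{lemm}
\begin{proof} The Fermat curve $Y\cap\{x_3=0\}$ is connected and stable under $g$, so $\sigma$ is nonzero on its image $C\subset Z$. As $\ell$ divides $q+1$, the Jacobian of this Fermat curve is isogenous to a power of $E_0$ (see \cite{SK}). The same then holds for the Jacobian $J$ of $C$, and ${\rm Hom}(E_0,J)$ has rank $4\dim J$. The injection
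$${\rm Hom}(E_0,J)/\ell\rightarrow{\rm Hom}(E_0[\ell],J[\ell])$$
is therefore bijective. A Poincar\'e divisor on $J\times C$ identifies $H^1(C,\Lambda)$ with $H^1(J,\Lambda)={\rm Hom}(J[\ell],\Lambda)$. We can thus choose $h:E_0\rightarrow J$ with $h^*(\sigma_{\mid C})=\sigma_0$. We obtain $\Gamma$ by pulling this divisor back to $E_0\times C$ and pushing it forward to $E_0\times Z$.
\end{proof}

\section{A threefold answering Question \ref{question}(a)\label{secthree}}
Let $E$ be an elliptic curve over $k$ with $j(E)\notin\F$, and let $\tau\in E$ be a point of order $\ell$. We let $G$ act on $E$, with $g$ acting as the translation by $\tau$ and $\iota$ as $-1$. Then $E/G\cong\PP^1$. By resolution of singularities for threefolds \cite{CP}, there is a smooth projective threefold $X$ with a birational morphism
$$X\rightarrow (Y\times E)/G$$
which is an isomorphism over the smooth locus. Let $f:X\rightarrow E/G=\PP^1$ be the induced morphism. Its generic fiber $X_K$, where $K=k(\PP^1)$, is the twist of $Y$ by the Galois extension $k(E)/K$.

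\begin{lemm}\label{legeom} (i) The surface $X_K$ has a point over the completion $K_b$ of $K$ at any $b\in\PP^1(k)$. Every fiber of $f$ has a component of multiplicity $1$.

(ii) The threefold $X$ is unirational and simply connected.
\end{lemm}
\begin{proof} A decomposition group at $b$ is the stabilizer in $G$ of a point of $E$. It contains no nontrivial translation, so it is trivial or conjugate to $\langle\iota\rangle$. It thus fixes a point of $Y$, and this gives a $K_b$-point of $X_K$. This point extends to a section of $f$ over the completed local ring at $b$. As $X$ is smooth, the section meets a component of multiplicity $1$ of the fiber. This proves (i).

The variety $(Y\times E)/\iota$ dominates $(Y\times E)/G$, so $X$ is unirational by Proposition \ref{propuni}. Let $X'\rightarrow X$ be a connected finite \'etale cover. A smooth surface in $\PP^3$ is simply connected, hence $X'_K=X_K\otimes_KK'$ for a finite separable extension $K'/K$. The cover is trivial along the local sections found above, so $K'/K$ is everywhere unramified. Thus $K'=K$.
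\end{proof}

The main point is the following computation.

\begin{theo}\label{theoindex} The degrees over $\PP^1$ of the curves in $X$ generate the ideal $\ell\Z$.
\end{theo}
\begin{proof} If $y\in Y$ is fixed by $\iota$, the curve $(\{y\}\times E)/\iota$ provides a $0$-cycle of degree $\ell$ on $X_K$.

Conversely, let $B:=E/\langle\tau\rangle$. The base change of $X_K$ to $k(B)$ is the generic fiber of
$$X_B:=(Y\times E)/\langle g\rangle\rightarrow B.$$
So it suffices to prove that $\ell$ divides $\deg(D/B)$ for any smooth projective curve $D$ mapping to $X_B$. Let $\eta\in H^1(B,\Lambda)$ be the class of the cover $E\rightarrow B$. The variety $X_B$ maps to $Z\times B$, and both covers $Y\rightarrow Z$ and $E\rightarrow B$ pull back to the cover $Y\times E\rightarrow X_B$. As in \cite{Vrep}, we get
$$\sigma=\eta\ \ {\rm in}\ H^1(X_B,\Lambda).$$
Since $\eta\neq0$, there is a class $\eta'\in H^1(B,\Lambda)$ with $\int_B\eta\cup\eta'=1$. Then
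$$\deg(D/B)=\int_D\eta\cup\eta'=\int_D\sigma\cup\eta'\ \ {\rm in}\ \Lambda.$$
The curve $B$ is isogenous to $E$, so $j(B)\notin\F$, and the last integral is zero by Corollary \ref{corovan} below.
\end{proof}

\begin{coro} The smooth projective surface $X_K$ over $K=k(\PP^1)$ is geometrically unirational and has points over all the completions $K_b$, but it has no $0$-cycle of degree $1$.
\end{coro}

To complete the proof of Theorem \ref{theo1}, it remains to produce the class $\alpha$.

\begin{lemm} There exists $\alpha\in H^4(X,\Z_\ell(2))$ with $f_*\alpha=1$.
\end{lemm}
\begin{proof} As $X$ is simply connected, $H^2(X,\Z_\ell(1))$ has no torsion. By Poincar\'e duality, we only have to show that the class of $f^*\mathcal{O}(1)$ is not divisible by $\ell$ in this group. If it were, the Kummer sequence would give a line bundle $L$ with $L^{\otimes\ell}\cong f^*\mathcal{O}(1)$. As $Y$ is simply connected, $L$ is trivial on $X_K$. Hence $L=\mathcal{O}_X(A)$ for a divisor $A$ supported on fibers of $f$. A rational function whose divisor is supported on fibers belongs to $K$, so $\ell A=f^*A'$ as divisors, for some divisor $A'$ of degree $1$ on $\PP^1$. By Lemma \ref{legeom}(i), all the coefficients of $A'$ are divisible by $\ell$, which is absurd.
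\end{proof}

\subsection{A vanishing result of Benoist--Ottem type\label{secvan}}
For $r=1$, the following statement is a form of the specialization argument of \cite{BO}. In Section \ref{secfour} we will need the case $r=2$, and it will matter that $S$ is allowed to be singular and reducible.

\begin{prop}\label{propvan} Let $r\in\{1,2\}$ and let $E_1,\ldots,E_r$ be elliptic curves over $k$. Assume that some valuation $v$ of $k$ satisfies $v(j(E_i))<0$ for all $i$. Then there exist nonzero classes $\eta_i\in H^1(E_i,\Lambda)$ such that
$$\xi:=\sigma\cup\eta_1\cup\ldots\cup\eta_r\in H^{r+1}(Z_k\times E_1\times\ldots\times E_r,\Lambda)$$
restricts to zero on every closed subscheme $S$ of dimension $\leq r$.
\end{prop}
\begin{proof} The valuation ring $\mathcal{O}$ of $v$ contains $\F$. It is strictly henselian, with algebraically closed residue field, since $k$ is algebraically closed. Put $j_i=j(E_i)$. The projective cubic $\mathcal{E}_i$ over $\mathcal{O}$ with equation
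$$y^2+xy=x^3-\frac{36x+1}{j_i-1728}$$
has generic fiber $E_i$, and its special fiber $N$ is a nodal cubic. By proper base change, $H^1(\mathcal{E}_i,\Lambda)=H^1(N,\Lambda)\cong\Lambda$. Let $\eta_i$ be a generator. The corresponding cover of $\mathcal{E}_i$ is proper and flat over $\mathcal{O}$, with reduced and connected special fiber. Its generic fiber is thus connected, that is, $\eta_i$ is nonzero on $E_i$. A morphism from a normal variety to $N$ either is constant or lifts to the normalization $\PP^1$, so that
\begin{equation}\label{eqnormal}\eta_i\ \text{pulls back to zero on any normal variety mapping to}\ N.\end{equation}

The class $\xi$ is defined on $Z_{\mathcal{O}}\times_{\mathcal{O}}\mathcal{E}_1\times_{\mathcal{O}}\ldots\times_{\mathcal{O}}\mathcal{E}_r$. The closure $\mathcal{S}$ of $S$ in this scheme is projective and flat over $\mathcal{O}$, so its reduced special fiber $S_0$ has dimension $\leq r$. As $H^{r+1}(\mathcal{S},\Lambda)=H^{r+1}(S_0,\Lambda)$, it is enough to prove that $\xi$ vanishes on $S_0$.

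Let $\Sigma\subset S_0$ be closed of dimension $\leq1$. Normalization does not change $H^2(\Sigma,\Lambda)$, so (\ref{eqnormal}) gives
\begin{equation}\label{eqcurve}(\sigma\cup\eta_i)_{\mid\Sigma}=0.\end{equation}
This settles the case $r=1$. For $r=2$, let $\nu:\widetilde{S}_0\rightarrow S_0$ be the normalization. In the exact sequence
$$0\rightarrow\Lambda\rightarrow\nu_*\Lambda\rightarrow\mathcal{Q}\rightarrow0,$$
the sheaf $\mathcal{Q}$ is supported on a closed subset $\Sigma$ of dimension $\leq1$. By (\ref{eqnormal}), $\nu^*\eta_1=0$, hence $\eta_{1\mid S_0}=\partial a$ for some $a\in H^0(\Sigma,\mathcal{Q})$, where $\partial$ is the connecting map. Therefore
$$\xi_{\mid S_0}=\pm\,\partial\big(a\cup(\sigma\cup\eta_2)_{\mid\Sigma}\big),$$
which is zero by (\ref{eqcurve}).
\end{proof}

We will combine this with the following result of Igusa.

\begin{theo}\label{theoigusa}{\rm \cite{Ig}} Let $j$ be transcendental over $\F$ and let $B$ be an elliptic curve over $\F(j)$ with invariant $j$. The image of the absolute Galois group of $\F(j)$ in ${\rm PGL}(B[\ell])$ is ${\rm PSL}_2(\F_\ell)$.
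\end{theo}

\begin{coro}\label{corovan} Let $B$ be an elliptic curve over $k$ with $j(B)\notin\F$. For any $\eta\in H^1(B,\Lambda)$, the class $\sigma\cup\eta$ vanishes on every curve in $Z_k\times B$.
\end{coro}
\begin{proof} Let $j=j(B)$. The classes $\eta$ with this property form a subspace of $H^1(B,\Lambda)$. It is nonzero, by Proposition \ref{propvan} applied to an extension to $k$ of the valuation at infinity of $\F(j)$. Choose a model of $B$ over $\F(j)$. The group ${\rm Aut}(k/\F(j))$ fixes $\sigma$ and permutes the curves in $Z_k\times B$, so it preserves this subspace. By Theorem \ref{theoigusa}, it acts irreducibly on $H^1(B,\Lambda)$.
\end{proof}

\section{The case of the Griffiths group\label{secfour}}
In this section $p$ is odd. We choose $c\in\F$ such that $c^2$ is the Legendre parameter of a supersingular elliptic curve; in particular $c\neq0,\pm1$. Let $t\in k\setminus\F$ and $s:=c+t$. We consider the elliptic curves
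\begin{align*}
E_0&:\ y_0^2=x_0(x_0-c)(x_0-c^{-1}),\\
E_1&:\ y_1^2=x_1(x_1-s)(x_1-s^{-1}),\\
E_2&:\ y_2^2=x_2(x_2-1)(x_2-t^\ell).
\end{align*}
The first one is defined over $\F$ and is supersingular. The other two are defined over $\F(t)$, and so is the fourfold
$$V:=Z\times E_1\times E_2.$$
Let $\Pi\cong(\Z/2)^2$ be the group of automorphisms of $V$ generated by $(\iota,-1,1)$ and $(1,-1,-1)$.

Let $T$ be the smooth Kummer surface of $E_1\times E_2$ over $k$. The automorphism $(-1,1)$ induces an involution $\iota$ of $T$, and $T/\iota$ is birational to $\PP^1\times\PP^1$. The fixed locus of the diagonal involution of $Z_k\times T$ is smooth, as $p\neq2$. We blow it up, and we now denote by $X$ the quotient of the blow-up by the involution. The fixed locus has become a divisor, so $X$ is a smooth projective fourfold. It is unirational by Proposition \ref{propuni}.

\begin{lemm}\label{letransfer} There are homomorphisms $\Phi:\CH_1(V_k)\rightarrow\CH_1(X)$ and $\Psi:\CH_1(X)\rightarrow\CH_1(V_k)$ such that $\Psi\circ\Phi=\sum_{h\in\Pi}h_*$.
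\end{lemm}
\begin{proof} By construction we have morphisms of smooth projective fourfolds
$$V_k\stackrel{\mu}{\longleftarrow}V'\stackrel{\nu}{\longrightarrow}Z_k\times T\stackrel{\mu'}{\longleftarrow}V''\stackrel{\nu'}{\longrightarrow}X,$$
where $\mu,\mu'$ are equivariant blow-ups and $\nu,\nu'$ are quotients by involutions. We take $\Phi=\nu'_*\mu'^*\nu_*\mu^*$ and $\Psi=\mu_*\nu^*\mu'_*\nu'^*$. The formula follows because $\mu_*\mu^*$ and $\mu'_*\mu'^*$ are the identity, while each of $\nu^*\nu_*$ and $\nu'^*\nu'_*$ is the sum of the identity and the corresponding involution.
\end{proof}

\subsection{An obstruction to divisibility}
Suppose that $E$ is an elliptic curve over a field $K\supset\F$, with $E[\ell]\subset E(K)$. Any class in $H^1(E_{\overline{K}},\Lambda)={\rm Hom}(E[\ell],\Lambda)$ has a unique lift $\eta\in H^1(E,\Lambda)$ which vanishes at the origin, namely the push-out of the torsor $\ell:E\rightarrow E$. We call such a lift \emph{normalized}. Evaluation at points defines a homomorphism
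$$E(K)/\ell\rightarrow H^1(K,\Lambda),\qquad P\mapsto\eta(P).$$
One has $(-1)^*\eta=-\eta$, and translation by $P$ changes $\eta$ into $\eta+\eta(P)$. In particular, $\eta$ is invariant under translation by rational points of order $2$.

We put
$$b_1:=\frac{s}{c}+\frac{c}{s},\qquad b_2:=sc+\frac{1}{sc},$$
so that $b_1-b_2=(s-s^{-1})(c^{-1}-c)\neq0$. Let $K_0\subset k$ be the finite Galois extension of $\F(t)$ generated by the coordinates of the points of $E_1[\ell]$ and $E_2[\ell]$, and by a square root of $(b_1-b_2)/(1-t^\ell)$.

Both $j(E_1)$ and $j(E_2)$ have a pole at $t=\infty$. We apply Proposition \ref{propvan} to a valuation of $k$ above this place, and we denote by $\eta_1,\eta_2$ the normalized lifts over $K_0$ of the resulting classes. By (\ref{eqanti}), the class
$$\xi:=\sigma\cup\eta_1\cup\eta_2\in H^3(V_{K_0},\Lambda)$$
is invariant under $\Pi$.

Let now $K$ be a finite extension of $\F(t)$, or the field $\F((t))$. It has cohomological dimension $1$. For any projective $K$-scheme $S$, the Hochschild--Serre spectral sequence therefore gives an exact sequence, functorial in $S$,
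\begin{equation}\label{eqHS}0\rightarrow H^1(K,H^2(S_{\overline{K}},\Lambda))\rightarrow H^3(S,\Lambda)\rightarrow H^3(S_{\overline{K}},\Lambda).\end{equation}
A $1$-cycle $z$ on $S$, with support $|z|$, thus defines a map
$$\int_z:\ H^3(S,\Lambda)\rightarrow H^3(|z|,\Lambda)=H^1(K,H^2(|z|_{\overline{K}},\Lambda))\rightarrow H^1(K,\Lambda),$$
the last arrow being induced by evaluation on $z_{\overline{K}}$. If $S$ is smooth, this is the cup-product with the class of $z$, followed by push-forward to ${\rm Spec}\,K$. In that case it depends only on the class of $z$ in $\CH_1(S)$, and it satisfies the projection formula for correspondences.

Deducing non-divisibility from a statement on supports of cohomology classes goes back to \cite{BE} and \cite{Sch02}. In our setting it takes the following form.

\begin{prop}\label{propobs} Let $K\subset k$ be a finite extension of $K_0$ and $z$ a $1$-cycle on $V_K$. If $z_k\in\ell\,\CH_1(V_k)$, then $\int_z\xi=0$ in $H^1(K,\Lambda)$.
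\end{prop}
\begin{proof} By spreading out and specializing, $z$ is already divisible by $\ell$ in $\CH_1(V_{\overline{K}})$. A relation expressing this involves finitely many curves and surfaces. Taking their images in $V_K$, we find a closed subscheme $S\subset V_K$ of dimension $\leq2$, containing $|z|$, such that $z_{\overline{K}}\in\ell\,\CH_1(S_{\overline{K}})$. Evaluation on $z_{\overline{K}}$ is then the zero map $H^2(S_{\overline{K}},\Lambda)\rightarrow\Lambda$.

By Proposition \ref{propvan}, $\xi$ vanishes in $H^3(S_{\overline{K}},\Lambda)=H^3(S_k,\Lambda)$. Hence $\xi_{\mid S}$ lies in the subgroup $H^1(K,H^2(S_{\overline{K}},\Lambda))$ of (\ref{eqHS}). By functoriality, the restriction of $\int_z$ to this subgroup is induced by evaluation on $z_{\overline{K}}$, so it is zero.
\end{proof}

\subsection{A sequence of curves of genus $3$}
Our cycles come from genus $3$ curves mapping to a product of three elliptic curves. Such curves are studied in \cite{BST} and \cite{HLP}. Here we obtain infinitely many of them by replacing $E_2$ with its Frobenius twists. We will separate them by quadratic characters, as in Nori's argument \cite{Nori}.

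Let $n\geq1$. We put $M=\ell p^n$ and $\lambda=t^M$, and we consider the curve
$$E_2^{(n)}:\ W^2=U(U-1)(U-\lambda).$$
The iterated Verschiebung $\psi:E_2^{(n)}\rightarrow E_2$ is an isogeny of degree $p^n$ defined over $\F(t)$. Let $a\in k$ be a solution of
\begin{equation}\label{eqa}a+a^{-1}=u,\qquad{\rm where}\ \ u:=\frac{b_1-\lambda b_2}{1-\lambda},\end{equation}
and let $K_n:=K_0(a)$. We have
\begin{equation}\label{equ}u-b_2=\frac{b_1-b_2}{1-\lambda},\qquad u-b_1=\lambda(u-b_2),\end{equation}
\begin{equation}\label{eqQ}sc(1-\lambda)(u\pm2)=Q_\pm,\qquad{\rm where}\ \ Q_\pm:=(s\pm c)^2-t^M(sc\pm1)^2\in\F[t].\end{equation}

\begin{lemm}\label{lefields} Infinitely many distinct quadratic extensions of $K_0$ occur among the $K_n$.
\end{lemm}
\begin{proof} By (\ref{eqQ}), $K_n=K_0(\sqrt{Q_+Q_-})$. The polynomial $Q_+$ has degree $M+2$. As $c^2\neq1$, none of its roots satisfies $t=0$, $s=-c$ or $sc=-1$. Its roots are thus solutions of $m(t)^2=t^M$, where $m=(s+c)/(sc+1)$ is a rational function of degree $1$. Since $p$ divides $M$, the derivative of $m^2-t^M$ is $2mm'$, so these roots are simple.

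We have $Q_+-Q_-=4sc(1-t^M)$. A common root of $Q_+$ and $Q_-$ therefore satisfies $s=0$, or $m^2=1$, that is, $s=\pm1$. It follows that $Q_+Q_-$ has at least $M-1$ simple roots. The number of branch points of $K_n/\F(t)$ thus tends to infinity with $n$.
\end{proof}

Let $r_1=c$, $r_2=c^{-1}$, $r_3=as$, $r_4=as^{-1}$. Then
\begin{equation}\label{eqr}(r_3-r_1)(r_4-r_2)=a(u-b_1),\qquad(r_3-r_2)(r_4-r_1)=a(u-b_2).\end{equation}
By (\ref{equ}), these products are nonzero, so the $r_i$ are distinct. We define $D_a$ to be the normalization of the curve
$$\{x_0=ax_1\}\subset E_0\times E_1.$$
It is the $(\Z/2)^2$-cover of the $x_0$-line composed of two double covers, branched at $\{0,\infty,r_1,r_2\}$ and $\{0,\infty,r_3,r_4\}$. In particular it is smooth and geometrically connected over $K_n$.

Since $1-\lambda=(1-t^\ell)^{p^n}$, there is an $e\in K_0$ with $e^2=u-b_2$. Consider on $D_a$ the functions
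\begin{equation}\label{eqpi}U=\kappa\,\frac{x_0-r_1}{x_0-r_2},\qquad W=\frac{\kappa(r_1-r_2)}{(x_0-r_2)^2}\cdot\frac{y_0y_1}{e\,x_1},\qquad{\rm where}\ \ \kappa:=\frac{r_4-r_2}{r_4-r_1}.\end{equation}
By (\ref{equ}) and (\ref{eqr}), $U$ takes the values $0,\infty,\lambda,1$ at $x_0=r_1,r_2,r_3,r_4$. Using $(y_0y_1/x_1)^2=a^{-1}\prod_i(x_0-r_i)$, we find that
$$U(U-1)(U-\lambda)=\frac{\kappa^2(r_1-r_2)^2\prod_i(x_0-r_i)}{(r_3-r_2)(r_4-r_1)(x_0-r_2)^4}=W^2.$$
Thus (\ref{eqpi}) defines a morphism $\pi_a:D_a\rightarrow E_2^{(n)}$ over $K_n$, which identifies $E_2^{(n)}$ with $D_a/(-1,-1)$. It satisfies
\begin{equation}\label{eqform}\pi_a^*\Big(\frac{dU}{W}\Big)=e\,\frac{x_1\,dx_0}{y_0y_1}.\end{equation}
The two projections and $\psi\circ\pi_a$ map $D_a$ to $E_0\times E_1\times E_2$. Given $\sigma_0\in H^1(E_0,\Lambda)$, we put
$$\varepsilon_n:=\int_{D_a}\sigma_0\cup\eta_1\cup\eta_2\in H^1(K_n,\Lambda).$$

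\begin{lemm}\label{lesign} If $K_n\neq K_0$, the nontrivial element of ${\rm Gal}(K_n/K_0)$ maps $\varepsilon_n$ to $-\varepsilon_n$.
\end{lemm}
\begin{proof} The conjugate of $\varepsilon_n$ is the integral of the same class over $D_{1/a}$. For $i=0,1$, the involution $\theta_i(x_i,y_i)=(1/x_i,\,y_i/x_i^2)$ of $E_i$ is the composition of $-1$ and the translation by the point $(0,0)$, which has order $2$. The pair $(\theta_0,\theta_1)$ induces an isomorphism $\phi:D_a\rightarrow D_{1/a}$ commuting with the changes of sign of $y_0$ and $y_1$. Hence
$$\pi_{1/a}\circ\phi=\theta_2\circ\pi_a$$
for an automorphism $\theta_2$ of the curve $E_2^{(n)}$ commuting with $-1$. As $j(E_2^{(n)})\notin\F$, $\theta_2$ is the composition of $\pm1$ and a translation by a $2$-torsion point. The substitution $(\theta_0,\theta_1)$ changes the sign of the right hand side of (\ref{eqform}), so the sign is $-1$. Thus $\theta_0,\theta_1,\theta_2$ change the signs of $\sigma_0$, $\eta_1$ and $\psi^*\eta_2$ respectively, and the lemma follows.
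\end{proof}

\begin{prop}\label{propnonzero} There exists $\sigma_0\in H^1(E_0,\Lambda)$ such that $\varepsilon_n\neq0$ for all $n\geq1$.
\end{prop}
\begin{proof} We compute at the place $t=0$, where $E_1$ specializes to $E_0$ and $E_2$ acquires a node. Let $R=\F((t))$, with valuation $v$.

\emph{Step 1: the choices.} The curve $E_1$ extends to an elliptic curve $\mathcal{E}_1$ over $\F[[t]]$ with special fiber $E_0$. Over $R$, the curve $E_2$ is a Tate curve. Its parameter has valuation $2\ell$, hence is an $\ell$-th power. It follows that $E_1[\ell]$ and $E_2[\ell]$ are rational over $R$, and that $E_2(R)/\ell\cong\Z/\ell$. Moreover $b_1-b_2$ is a unit at $t=0$. So $K_0$ admits $\F(t)$-embeddings into $R$.

As $E_2(R)/\ell$ injects into $H^1(R,E_2[\ell])$, the normalized classes on $E_{2,R}$ which vanish at all points of $E_2(R)$ form a proper subspace. On the other hand, $\F(j(E_2))\subset\F(t^\ell)\subset\F(t)$ is a tower of solvable Galois extensions, and ${\rm PSL}_2(\F_\ell)$ is simple and nonabelian. By Theorem \ref{theoigusa}, ${\rm Gal}(K_0/\F(t))$ thus acts irreducibly on $E_2[\ell]$. We can therefore fix an embedding $K_0\subset R$ for which
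\begin{equation}\label{eqinj}\eta_2:E_2(R)/\ell\rightarrow H^1(R,\Lambda)\ \ \text{is injective.}\end{equation}
The normalized class $\eta_1$ extends to $\mathcal{E}_1$, and its restriction $\overline{\eta}_1$ to the special fiber is nonzero. We choose $\sigma_0$ such that $\int_{E_0}\sigma_0\cup\overline{\eta}_1=1$. These choices do not depend on $n$.

By (\ref{eqQ}), $v(u-2)=2$ and $v(u+2)=0$. Hence the embedding extends to $K_n$, and $a\equiv1$ modulo $t$. We will prove that the image of $\varepsilon_n$ in $H^1(R,\Lambda)$ is nonzero.

\emph{Step 2: reduction to a point of $E_2^{(n)}$.} The equation $x_0=ax_1$, read in $\PP^1$, defines a closed subscheme $\mathcal{D}\subset E_0\times\mathcal{E}_1$ which is finite and flat over $\PP^1_{\F[[t]]}$. Its special fiber is the union of the graphs $\Delta_+$ and $\Delta_-$ of the automorphisms $\pm1$ of $E_0$. By proper base change, the degrees on $\Delta_+$ and $\Delta_-$ give an isomorphism $H^2(\mathcal{D},\Lambda)\cong\Lambda^2$. The class $\sigma_0\cup\eta_1$ has degrees $(1,-1)$.

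Choose $P\in E_0(\F)$ with $2P\neq0$. The scheme $\mathcal{D}$ is \'etale over $\PP^1_{\F[[t]]}$ at the points $(P,\pm P)$. These points thus lift to sections $P_\pm=(P,\pm P')$ contained in the smooth locus of $\mathcal{D}$. The Cartier divisor $P_+-P_-$ also has degrees $(1,-1)$, so that
$$\sigma_0\cup\eta_1=c_1(\mathcal{O}(P_+-P_-))\ \ {\rm in}\ H^2(\mathcal{D},\Lambda).$$
We pull this relation back to $D_{a,R}$. Since $\pi_a(P_-)=-\pi_a(P_+)$, we obtain
$$\varepsilon_n=2\,\eta_2\big(\psi(\pi_a(P_+))\big)\ \ {\rm in}\ H^1(R,\Lambda).$$
The degree of $\psi$ is prime to $\ell$. By (\ref{eqinj}), it only remains to see that $\pi_a(P_+)$ is not divisible by $\ell$ in $E_2^{(n)}(R)$.

\emph{Step 3: the component met by this point.} The elements $as-c=r_3-r_1$ and $ac-s=sc(r_4-r_2)$ have positive valuations. These valuations add up to $M$, by (\ref{equ}) and (\ref{eqr}). The difference of the two elements is $(a+1)t$, which has valuation $1$. As $r_4-r_1$ is a unit, we conclude that $i:=v(\kappa)$ equals $1$ or $M-1$. By (\ref{eqpi}), the coordinate $U$ of $\pi_a(P_+)$ has valuation $i$.

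The curve $E_2^{(n)}$ has reduction type $I_{2M}$. Formally near the node, with $W'=W/\sqrt{U-1}$, its equation is
$$(U-\lambda/2-W')(U-\lambda/2+W')=\lambda^2/4.$$
At $\pi_a(P_+)$, the sum of the two factors has valuation $i<M$, so their valuations are $i$ and $2M-i$. This means that the image of $\pi_a(P_+)$ in the component group $\Z/2M$ of the N\'eron model is $\pm i$. As $\ell$ divides $M$ and does not divide $i$, this image is not divisible by $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}] Let $\sigma_0$ be as in Proposition \ref{propnonzero}, and let $\Gamma$ be given by Lemma \ref{lecorr}. Applying the correspondence $\Gamma\times\Delta_{E_1\times E_2}$ to the push-forward of $D_a$ in $E_0\times E_1\times E_2$, we get cycles $z_n\in\CH_1(V_{K_n})$. By the projection formula, $\int_{z_n}\xi=\varepsilon_n$.

By Lemma \ref{lefields}, there is an infinite set $I$ of integers such that the $K_n$, $n\in I$, are distinct quadratic extensions of $K_0$. We claim that the cycles $\Phi(z_{n,k})$, $n\in I$, are linearly independent in $\CH_1(X)/\ell$. Suppose that a finite sum $\sum m_n\Phi(z_{n,k})$ is divisible by $\ell$, and let $K$ be the compositum of the fields $K_n$ involved. By Lemma \ref{letransfer}, the cycle
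$$z:=\sum_{h\in\Pi}\sum_nm_n\,h_*z_n\in\CH_1(V_K)$$
becomes divisible by $\ell$ over $k$. As $\xi$ is $\Pi$-invariant, Proposition \ref{propobs} gives
$$0=\int_z\xi=4\sum_nm_n\varepsilon_n\ \ {\rm in}\ H^1(K,\Lambda).$$
Each $\varepsilon_n$ remains nonzero over $K$, because $[K:K_n]$ is a power of $2$. By Lemma \ref{lesign}, ${\rm Gal}(K/K_0)$ acts on $\varepsilon_n$ through the quadratic character of $K_n/K_0$. These characters are distinct, so the $\varepsilon_n$ are linearly independent, and $\ell$ divides every $m_n$. This proves the claim.

The group $\CH_1(X)/\ell$ is thus infinite. As $X$ is unirational, Lemma \ref{leBS} shows that $\Griff_1(X)[\ell]$ is infinite as well.
\end{proof}

\end{document}
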